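\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title[Sharp $C^{1,\alpha}$ regularity in optimal transportation]
{Sharp interior and global $C^{1,\alpha}$ regularity\\
of potential functions in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider optimal transportation between densities bounded above and
below, with a $c$-convex target. For every twisted, nondegenerate $C^2$ cost
satisfying Loeper's maximum principle, which is a necessary condition, we
prove that the potential is strictly $c$-concave and locally $C^{1,\alpha}$.
The source domain is arbitrary. If it is also $c$-convex, the estimate holds
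up to the boundary; this extends Caffarelli's boundary $C^{1,\alpha}$ theorem
to costs satisfying (A3w). The exponent is independent of the cost and the
domains, and its dependence on the density bounds is of optimal order in
every dimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns optimal transportation between densities which are only
bounded above and below. Trudinger and Wang \cite{TW1} showed that if the cost
satisfies the strong curvature condition (A3) of \cite{MTW} and the target is
$c$-convex, then the potential is $C^1$ and its dual is strictly $c$-concave.
Here we replace (A3) by a condition which is necessary, and we improve $C^1$
to $C^{1,\alpha}$ with an exponent of optimal order. When both domains are
$c$-convex, the estimate holds up to the boundary.

Fix bounded domains $\Om,\Om^*\subset\R^n$, $n\ge2$. Let $f$ and $g$ be
positive measurable densities on $\Om$ and $\Om^*$, of equal mass, such that
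\begin{equation}\label{kappa}
 \kappa:=\frac{\sup f\,\sup g}{\inf f\,\inf g}<\infty .
\end{equation}
The potentials $(u,v)$ maximize $\int fu+\int gv$ under the constraint
$u(x)+v(y)\le c(x,y)$, and are chosen so that
\begin{equation}\label{dual}
 u(x)=\min_{y\in\ol{\Om^*}}\{c(x,y)-v(y)\},\qquad
 v(y)=\min_{x\in\ol\Om}\{c(x,y)-u(x)\}.
\end{equation}
The optimal mapping $T$ is given almost everywhere by $Du(x)=c_x(x,T(x))$.
The conditions (A1), (A2) and (L) in our main result are stated below.

\begin{theorem}\label{T1}
Let $c\in C^2$ satisfy {\rm(A1)} and {\rm(A2)}. Assume that $\Om^*$ is
$c$-convex with respect to $\Om$ and that {\rm(L)} holds. There is a constant
$\eps_n>0$, depending only on $n$, such that the following statements hold with
\begin{equation}\label{alpha}
 \alpha=\eps_n\kappa^{-1/2}\quad\text{if } n\ge3,\qquad
 \alpha=\eps_2\kappa^{-1/4}\quad\text{if } n=2 .
\end{equation}

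{\rm(i)} The potential $u$ is strictly $c$-concave in $\Om$ and belongs to
$C^{1,\alpha}_{\rm loc}(\Om)$. The mapping $T$ is a homeomorphism from $\Om$
onto an open subset of $\Om^*$ of full measure. For every compact
$X_0\subset\Om$,
\begin{equation}\label{main}
 C^{-1}|x-x'|^{1/\alpha}\le|T(x)-T(x')|\le C|x-x'|^\alpha
 \qquad\forall\ x,x'\in X_0,
\end{equation}
where $C$ depends only on $c,\Om,\Om^*,\kappa$ and $X_0$.

{\rm(ii)} If $\Om$ is also $c$-convex with respect to $\Om^*$, then $T$ extends
to a homeomorphism from $\ol\Om$ onto $\ol{\Om^*}$, and \eqref{main} holds with
$X_0=\ol\Om$. Both $u$ and $v$ are strictly $c$-concave and $C^{1,\alpha}$ up
to the boundary.
\end{theorem}

The domains need not be smooth or uniformly $c$-convex, and no structure
condition is imposed on $c$ outside $\ol\Om\times\ol{\Om^*}$. The next theorem
shows that neither the hypotheses of (i) nor the powers of $\kappa$ in
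\eqref{alpha} can be improved. We do not determine the best constant $\eps_n$.

\begin{theorem}\label{T2}
{\rm(i)} Let $c\in C^2$ satisfy {\rm(A1)} and {\rm(A2)}, and let $\Om^*$ be the
interior of its closure. If $u\in C^1(\Om)$ whenever $f$ and $g$ are smooth and
positive on the closed domains, then $\Om^*$ is $c$-convex with respect to
$\Om$ and {\rm(L)} holds.

{\rm(ii)} Let $c=-x\cdot y$. For every $k\ge6$ there are convex domains
$\Om,\Om^*$ and densities with $\kappa\le C_0k^2$ if $n\ge3$, and
$\kappa\le C_0k^4$ if $n=2$, such that $u\notin C^{1,\beta}_{\rm loc}(\Om)$ for
any $\beta>1/(k-1)$. Here $C_0$ is an absolute constant.
\end{theorem}

For the quadratic cost, interior and global $C^{1,\alpha}$ regularity for some
$\alpha>0$ are due to Caffarelli \cite{C1,C2}; Jhaveri and Savin \cite{JS}
treat doubling measures. Under (A3), Loeper \cite{Lo} and Liu \cite{Li} found
exponents depending only on $n$; see Hong and Wang \cite{HW} for boundary
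regularity in that case.

Under the degenerate condition (A3w), global regularity for smooth densities
and uniformly $c$-convex domains was proved in \cite{TW2}. For bounded
densities, the results known to us on domains are all interior. Figalli, Kim
and McCann \cite{FKM} assume uniform $c$-convexity; see also V\'etois
\cite{Ve}. Guillen and Kitagawa \cite{GK1,GK2} assume a quantitative form of
(L) on larger domains, and in \cite{GK2} they need only two derivatives. Chen
and Wang \cite{CW} assume that either the source is compactly contained in a
larger domain where (A3w) holds, or $n\le4$. Rankin \cite{R} extended the first
alternative to generated Jacobian equations. On compact manifolds without
boundary, bi-H\"older estimates under (A3w), with an unspecified exponent, were
recently obtained in \cite{O}.

Theorem~\ref{T1}(i) removes these additional hypotheses on the domains, and to
our knowledge Theorem~\ref{T1}(ii) is the first boundary estimate for bounded
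densities under (A3w). The rates \eqref{alpha} appear to be new even for the
quadratic cost. In that case Wang \cite{W} showed that $\alpha$ must tend to
zero as $\kappa\to\infty$, and Forzani and Maldonado \cite{FM} gave an explicit
interior exponent. The analogous question for the integrability of $D^2u$ in
the plane is studied in \cite{LYYZ}. Theorem~\ref{T2}(i) is essentially known
from \cite{MTW} and \cite{Lo}; we include the short proof in our generality.

We now state the assumptions. We take $c\in C^2(\R^n\times\R^n)$, although only
its values near $\ol\Om\times\ol{\Om^*}$ matter.

\smallskip
\noindent(A1) The map $c_x(x,\cdot)$ is injective on $\ol{\Om^*}$ for each
$x\in\ol\Om$, and $c_y(\cdot,y)$ is injective on $\ol\Om$ for each
$y\in\ol{\Om^*}$.

\noindent(A2) $\det c_{xy}\ne0$ on $\ol\Om\times\ol{\Om^*}$.

\smallskip
\noindent The domain $\Om^*$ is \emph{$c$-convex with respect to $\Om$} if
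$c_x(x,\Om^*)$ is convex for every $x\in\Om$. The $c$-convexity of $\Om$ is
defined symmetrically. Loeper's maximum principle is the following condition.

\smallskip
\noindent(L) For all $x_0,x\in\Om$, the difference $c(x_0,y)-c(x,y)$, as a
function of $q=c_x(x_0,y)\in c_x(x_0,\Om^*)$, is quasiconvex; that is, its
sublevel sets are convex.

\smallskip
For $c\in C^4$, condition (A3w) reads
$\partial_{q_kq_l}c_{x_ix_j}\xi_i\xi_j\eta_k\eta_l\le0$ for $\xi\perp\eta$,
where $q=c_x(x,y)$, and (A3) is its strict form. When both domains are
$c$-convex, (L) is equivalent to (A3w) on $\Om\times\Om^*$ \cite{Lo,KM}. For
general $\Om$, (L) holds provided (A1), (A2) and (A3w) hold along the
$c$-segments which join points of $\Om$ \cite{KM}. We show in \S\ref{s:rem}
that even (A3) does not give $u\in C^1$ if it is assumed on $\Om\times\Om^*$
alone.

The proof of Theorem~\ref{T1} rests on a four point inequality for
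$G=c-u-v$, namely
\begin{equation}\label{four}
 G(x_0,y_0)\le K\max\{G(x_0,y_1),\,G(x_1,y_1),\,G(x_1,y_0)\}.
\end{equation}
We obtain it without Aleksandrov estimates and without extending the
potentials, so sections are allowed to meet the boundary. After fixing notation
in \S\ref{s:not}, we show in \S\ref{s:three} and \S\ref{s:quant} that (L)
implies a quantitative convexity in each variable. This gives the volume
estimates of \S\ref{s:vol}, from which \eqref{four} follows in \S\ref{s:four}.
In \S\ref{s:growth} and \S\ref{s:strict} we deduce that sections of small height
are small. On small sections $K$ is of order $\sqrt\kappa$, which proves the
theorem for $n\ge3$ in \S\ref{s:proof}. The case $n=2$ is completed in
\S\ref{s:two}. Section 3 contains the proof of Theorem~\ref{T2} and some
remarks, including an extension to doubling measures.

\section{Proof of Theorem 1}

\subsection{Sections and charts}\label{s:not}
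Write $X=\ol\Om$, $Y=\ol{\Om^*}$ and
\[
 G(x,y)=c(x,y)-u(x)-v(y)\ge0,\qquad \Gamma=\{G=0\}\subset X\times Y .
\]
We regard $\Gamma$ as a multivalued map. By \eqref{dual}, the sets $\Gamma(x)$
and $\Gamma^{-1}(y)$ are nonempty, and the Lipschitz constant of $G$ is
controlled by $c$ and the domains. We call $u$ \emph{strictly $c$-concave} at
$x$ if $\Gamma^{-1}(y)=\{x\}$ for all $y\in\Gamma(x)$, and similarly for $v$.
The \emph{sections} are the sets
\[
 S(y,h)=\{x\in X: G(x,y)\le h\},\qquad S^*(x,h)=\{y\in Y: G(x,y)\le h\}.
\]
They have positive measure when $h>0$.

We call $c_y(\cdot,y)$ the \emph{$y$-chart} of $X$, and $c_x(x,\cdot)$ the
\emph{$x$-chart} of $Y$. By (A1), (A2) and compactness, the charts are
uniformly bi-Lipschitz, and they are local $C^1$ diffeomorphisms with
equicontinuous derivatives. Convex combinations are taken in the chart
indicated, while Lebesgue measure $|\cdot|$ refers to the original coordinates.

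By continuity, $Y$ is convex in the $x$-chart for every $x\in X$, and (L) gives
\begin{equation}\label{L}
 G(x_0,\cdot)-G(x,\cdot)\ \text{ is quasiconvex on $Y$ in the $x_0$-chart},
 \qquad x_0,x\in X .
\end{equation}
The maximum of these functions over $x$ is $G(x_0,\cdot)$. Hence $S^*(x_0,h)$
is convex in the $x_0$-chart, as observed in \cite{FKM,Li}.

By Kantorovich duality \cite[Theorem 5.10]{Vi}, there is a measure concentrated
on $\Gamma$ with marginals $f\,dx$ and $g\,dy$. Put $\lambda=\inf f/\sup g$ and
$\lambda^*=\inf g/\sup f$, so that $\lambda\lambda^*=1/\kappa$. Since
$|Y\setminus\Om^*|=0$, we have, for compact $E\subset X$ and $E^*\subset Y$,
\begin{equation}\label{mass}
 |\Gamma(E)|\ge\lambda|E\cap\Om|,\qquad |\Gamma^{-1}(E^*)|\ge\lambda^*|E^*| .
\end{equation}

We treat the two parts of the theorem together. In case (i), $X_0$ is a compact
subset of $\Om$; in case (ii), $X_0=X$. The \emph{data} are
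$c,\Om,\Om^*,\kappa$ and $X_0$. Unless stated otherwise, $C$ denotes constants
depending on the data, and $C_0$ constants depending only on $n$.

There are $r,\rho>0$ and $\tau\in(0,\frac12]$, depending on the data, with the
following property. For $\bar x\in X_0$ and $y\in Y$ there is a compact set
$Z=Z(\bar x,y)\subset X$ with $|Z\setminus\Om|=0$ which, in the $y$-chart, is
convex, contains a ball of radius $r$, and satisfies
\begin{equation}\label{Z}
 x+2\tau(X-x)\subset Z\qquad\forall\ x\in X\cap B_\rho(\bar x).
\end{equation}
In particular $X\cap B_\rho(\bar x)\subset Z$. In case (ii) take $Z=X$. In case
(i) take for $Z$ the closed ball of small radius $r$ about $\bar x$ in the
$y$-chart, and then choose $\rho$ and $\tau$ small. We may assume that $Y$ also
contains a ball of radius $r$ in every chart.

\subsection{Condition (L) in the $x$ variable}\label{s:three}
The symmetry of (L) is known for $c$-convex domains; see \cite{Lo,LT}. We need
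it without any convexity of $X$. \emph{Let $x_0,x_1,x'\in X$, with $x'$ on the
segment from $x_0$ to $x_1$ in the $y_0$-chart. Then for every $y\in Y$ the
function $\phi=G(\cdot,y_0)-G(\cdot,y)$ satisfies}
\begin{equation}\label{three}
 \phi(x')\le\max\{\phi(x_0),\phi(x_1)\}.
\end{equation}

We may assume that the three points are distinct. The set $O$ of $y$ for which
\eqref{three} fails is relatively open in $Y$. For $y\in O$, let $y_s$ be the
segment from $y_0$ to $y$ in the $x'$-chart, and let
$F_i(s)=G(x',y_s)-G(x_i,y_s)$. Then $F_i(1)<F_i(0)$, so \eqref{L} gives
\[
 0\ge F_i'(0)=\big(c_y(x',y_0)-c_y(x_i,y_0)\big)\cdot\dot y_0,\qquad i=0,1 .
\]
The two vectors in parentheses are nonzero and have opposite directions. Hence
$\dot y_0$ is orthogonal to them, and $O$ lies in a hyperplane of the
$x'$-chart. Therefore $O$ is empty.

Taking the maximum over $y$ in \eqref{three}, we see that \emph{$S(y_0,h)$
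contains every point of $X$ which lies between two of its points in the
$y_0$-chart.}

\subsection{A quantitative form of (L)}\label{s:quant}
Let $M\ge1$. We say that a function $\psi$ on a convex set is
\emph{$M$-convex} if
\begin{equation}\label{Mconv}
 \psi(z_1)-\psi(z_0)\le M\big(\psi(z_2)-\psi(z_1)\big)^+
 \qquad\text{whenever } z_1=\tfrac12(z_0+z_2).
\end{equation}
This is a variant of the quantitative quasiconvexity of \cite{GK1}, whose
relation to (L) was studied by Jeong \cite{J}. Consider the functions
$G(x_0,\cdot)-G(x,\cdot)$ on $Y$ in the $x_0$-chart, and
$G(\cdot,y_0)-G(\cdot,y)$ on $Z(\bar x,y_0)$ in the $y_0$-chart. \emph{For each
$M>1$ there is $\delta>0$, depending on $M$ and the data, such that all these
functions are $M$-convex on convex subsets of diameter at most $\delta$. On
their whole domains they are $M$-convex for some $M$ depending on the data.}

Let $\psi$ be a nonconstant function of one of these two types, and let $Q$ be
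its domain. Then $\psi$ is quasiconvex and $Q$ contains a closed ball
$\ol B_r(\zeta)$. For the first type, the gradient of $\psi$ in the original
coordinates is
\[
 c_y(x_0,y)-c_y(x,y)=\int_0^1c_{yx}\big(x+t(x_0-x),y\big)\,dt\;(x_0-x),
\]
and its length is at least $|x_0-x|/C$. The second type is similar. Hence in
the chart $|D\psi(z)-D\psi(z')|\le\omega(|z-z'|)\,|D\psi(z)|$, with a modulus of
continuity $\omega$ depending only on the data.

Let $|z_2-z_0|\le\delta\le r$, and put $a=\psi(z_1)-\psi(z_0)$ and
$a'=\psi(z_2)-\psi(z_1)$. We may assume $a>0$, so that $a'\ge0$. Normalize
$|D\psi(z_1)|=1$. Choose $w$ such that $z_1+w\in\ol B_{r/2}(\zeta)$ and
$m:=|D\psi(z_1)\cdot w|\ge r/2$. Then $z_i+sw\in Q$ for $0\le s\le1$ and
$i=0,1,2$. Fix $\eta\in(0,\frac14)$. If $\delta$ is small, then
$s_0:=2(a+a')/m\le8\delta/r\le1$, and on $[0,s_0]$ the derivative of
$s\mapsto\psi(z_i+sw)$ differs from $D\psi(z_1)\cdot w$ by at most $\eta m$.

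If $D\psi(z_1)\cdot w>0$, take $s=(a+a')/((1+\eta)m)$. Then
$\psi(z_0+sw)\le\psi(z_2)$. By quasiconvexity
$\psi(z_1+\frac s2w)\le\psi(z_2)$, which gives
\[
 (1-\eta)(a+a')\le2(1+\eta)a' .
\]
If $D\psi(z_1)\cdot w<0$, take $s=(a+a')/((1-\eta)m)$. Then
$\psi(z_2+sw)\le\psi(z_0)$. Hence $\psi(z_1+\frac s2w)\le\psi(z_0)$, which gives
\[
 2(1-\eta)a\le(1+\eta)(a+a') .
\]
In both cases $a\le Ma'$ when $\eta$ is small. This proves the first assertion.
For the second, cut a segment into $2N$ equal parts, with $N$ so large that the
successive increments of $\psi$ satisfy $a_j\le2a_{j+1}^+$. Then
$a_1+\dots+a_N\le2^{N+1}a_{N+1}^+$, and if $a_{N+1}>0$ all later increments are
positive. So \eqref{Mconv} holds with $M=2^{N+1}$.

We draw two consequences. By \eqref{Mconv},
$\psi(z_1)-\psi(z_0)\le\frac M{M+1}(\psi(z_2)-\psi(z_0))^+$, and by iteration
\begin{equation}\label{shrink}
 \psi\big(z+2^{-k}(z'-z)\big)-\psi(z)
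 \le\Big(\frac M{M+1}\Big)^k\big(\psi(z')-\psi(z)\big)^+ .
\end{equation}
The second consequence is an inequality of Harnack type. \emph{Let
$P\subset S^*(x_1,h)$ be convex in the $x_1$-chart, let $N\ge2$ be an integer,
and let $y\in P$ and $y'\in y+(1-\frac1N)(P-y)$. Then}
\begin{equation}\label{harnack}
 G(x,y)\le NM^N\big(h+G(x,y')\big)\qquad\forall\ x\in X,
\end{equation}
\emph{where $M$ is the convexity constant on $P$. The same holds with the
variables exchanged, for convex $P\subset S(y_1,h)\cap Z(\bar x,y_1)$.}

To see this, note that $\psi=G(x_1,\cdot)-G(x,\cdot)\le h$ on $P$. Write
$y'=y+(1-\frac1N)(y''-y)$ with $y''\in P$, and cut the segment from $y$ to $y''$
into $N$ equal parts. The increments of $\psi$ satisfy $a_j\le Ma_{j+1}^+$ and
$a_N\le h-\psi(y')$. Hence $h-\psi(y)\le NM^N(h-\psi(y'))$. Finally,
$G(x,y)\le h-\psi(y)$ and $h-\psi(y')\le h+G(x,y')$.

\subsection{Volumes of sections}\label{s:vol}
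In each of the following estimates, $M$ is a convexity constant on the section
where the argument takes place, and $J$ bounds the ratio of the Jacobians of
the chart at any two points of that section. Both are bounded in terms of the
data, and both can be taken close to $1$ if the section has small diameter.
Let $h>0$ and $A\ge4M^4$.

\emph{If $y_0,y_1\in S^*(x,h)$, then}
\begin{equation}\label{inY}
 |S(y_0,Ah)\cap S(y_1,Ah)|\ge\lambda^*J^{-1}2^{-n}|S^*(x,h)| .
\end{equation}
Indeed, let $P=S^*(x,h)$ and $P'=\frac14y_0+\frac14y_1+\frac12P$. Then
$P'\subset y_i+\frac34(P-y_i)$ for $i=0,1$. By \eqref{harnack} with $N=4$, we
have $G(\cdot,y_i)\le Ah$ on $\Gamma^{-1}(P')$. Now apply \eqref{mass}.

\emph{If $\bar x\in X_0$ and $x_0,x_1\in S(y,h)\cap B_\rho(\bar x)$, then}
\begin{equation}\label{inX}
 |S^*(x_0,Ah)\cap S^*(x_1,Ah)|\ge\lambda J^{-1}\tau^n|S(y,h)| ,
\end{equation}
\emph{and $\tau$ may be replaced by $\frac12$ if $S(y,h)\subset B_\rho(\bar x)$.}
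The proof is the same, with $P=S(y,h)\cap Z(\bar x,y)$. By \S\ref{s:three} and
\eqref{Z}, this set is convex and contains $x_0+2\tau(S(y,h)-x_0)$.

\emph{If $G(x_0,y)>2NM^Nh$ for some $y\in S^*(x_1,h)$, then}
\begin{equation}\label{shell}
 |S^*(x_0,h)\cap S^*(x_1,h)|\le\frac{Jn}N\,|S^*(x_1,h)| .
\end{equation}
Indeed, let $P=S^*(x_1,h)$. By \eqref{harnack}, $S^*(x_0,h)$ does not meet
$y+(1-\frac1N)(P-y)$, and $1-(1-\frac1N)^n\le\frac nN$. The same estimate holds
with the variables exchanged, provided $S(y_1,h)\subset B_\rho(\bar x)$ for some
$\bar x\in X_0$.

\emph{If $H\ge h$ and $\sigma:=(\frac M{M+1})^k\le h/H$, then}
\begin{equation}\label{height}
 |S^*(x,H)|\le J2^{kn}|S^*(x,h)| .
\end{equation}
Indeed, fix $y_0\in\Gamma(x)$. For $y\in S^*(x,H)$ let $y'=y_0+2^{-k}(y-y_0)$,
choose $x'\in\Gamma^{-1}(y')$, and let $\psi=G(x,\cdot)-G(x',\cdot)$. Since
$\psi(y_0)\le0$ and $\psi(y)\le H$, \eqref{shrink} gives
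$G(x,y')=\psi(y')\le(1-\sigma)\psi(y_0)+\sigma H\le h$.

\subsection{The four point inequality}\label{s:four}
\emph{Let $\bar x\in X_0$, $x_0,x_1\in X\cap B_\rho(\bar x)$ and $y_0,y_1\in Y$.
Let $h>0$ be an upper bound for $G(x_0,y_1)$, $G(x_1,y_1)$ and $G(x_1,y_0)$.
Then $G(x_0,y_0)\le Kh$, with $K$ depending on the data. Moreover, there is
$\delta\in(0,\rho)$, depending on the data, such that one can take
$K=C_0\sqrt\kappa$ if}
\begin{equation}\label{small}
 S(y_1,64h)\subset B_\delta(\bar x),\qquad
 \operatorname{diam}S^*(x_1,64^2h)\le\delta .
\end{equation}

We have $x_0,x_1\in S(y_1,Ah)$ and $y_0,y_1\in S^*(x_1,h)$. By \eqref{inX},
\eqref{inY} and \eqref{height},
\begin{equation}\label{chain}
\begin{split}
 |S^*(x_0,A^2h)\cap S^*(x_1,A^2h)|
 &\ge\lambda J^{-1}\tau^n\,|S(y_1,Ah)|\\
 &\ge\lambda J^{-1}\tau^n\,|S(y_0,Ah)\cap S(y_1,Ah)|\\
 &\ge\kappa^{-1}J^{-2}(\tau/2)^n\,|S^*(x_1,h)|\\
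 &\ge\theta\kappa^{-1}\,|S^*(x_1,A^2h)|,
\end{split}
\end{equation}
where $\theta>0$ depends only on $n,\tau,A$ and upper bounds for $M$ and $J$.
Suppose that
\begin{equation}\label{large}
 G(x_0,y_0)>2NM^NA^2h .
\end{equation}
Then \eqref{shell} and \eqref{chain} give $N\le Jn\kappa/\theta$. Choosing a
larger $N$, we obtain the first assertion.

Now assume \eqref{small}. For $\delta$ small we have $M,J\le2$ on both sections.
We may then take $A=64$ and $\tau=\frac12$, so that $\theta$ depends only on
$n$. Under \eqref{large}, the exchanged form of \eqref{shell} applies to
$x_0\in S(y_1,Ah)$, and it improves the second inequality of \eqref{chain} by
the factor $N/(Jn)$. Hence \eqref{large} now implies $N^2\le4n^2\kappa/\theta$.
Let $N\ge2$ be the least integer violating this, and decrease $\delta$ so that
$M^N\le2$. Then $G(x_0,y_0)\le4NA^2h\le C_0\sqrt\kappa\,h$.

\subsection{Growth estimates}\label{s:growth}
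Call a rectangle $\{x_0,x_1\}\times\{y_0,y_1\}$ \emph{$K$-balanced} if the value
of $G$ at each corner is at most $K$ times the largest of its values at the
other three. The next step adapts an idea of \cite{FM}.

\emph{Let $(x_0,y_0)\in\Gamma$ with $x_0\in X_0$, and let $K\ge1$, $\rho'>0$.
Suppose that $\{x_0,x\}\times\{y_0,y\}$ is $K$-balanced whenever
$|x-x_0|\le\rho'$ and $G(x_0,y)\le\rho'$. Then, with $\beta=1/(4K)$,}
\begin{equation}\label{growth}
 |y-y_0|^{1+1/\beta}\le C\,G(x_0,y)\qquad\forall\ y\in Y,
\end{equation}
\emph{where $C$ depends also on $K$ and $\rho'$. The same holds with the
variables exchanged.}

Work in the $y_0$-chart with origin at $x_0$, and let $W=t\,Z(x_0,y_0)$. We fix
$t>0$ so small that $|x-x_0|\le\rho'$ on $W$, that $G(x_0,\cdot)\le\rho'$ on
$\Gamma(W)$, and that the convexity constant on $W$ satisfies
$(1+\frac1K)/M\ge1+\frac1{2K}$. For $x\in W$ let $x'=x/2$, choose
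$y\in\Gamma(x')$, and let $\phi=G(\cdot,y_0)-G(\cdot,y)$. By hypothesis
$G(x',y_0)\le KG(x_0,y)$. Hence
\[
 \Big(1+\frac1K\Big)G(x',y_0)\le\phi(x')-\phi(x_0)
 \le M\big(G(x,y_0)-G(x',y_0)\big)^+ .
\]
It follows that $G(x,y_0)\ge2(1+\beta)G(x',y_0)\ge2^{1+\beta}G(x',y_0)$. By
iteration, $G(\cdot,y_0)\le Cs^{1+\beta}$ on $sW$ for $0<s\le1$.

Now let $y$ be any point with $G(x_0,y)\le s^{1+\beta}\le\min\{\rho',1\}$. Using
the hypothesis again, $G(\cdot,y)\le Cs^{1+\beta}$ on $sW$. So the $C^1$ function
$G(\cdot,y_0)-G(\cdot,y)$ oscillates by at most $Cs^{1+\beta}$ on a ball of
radius $s/C$, while its gradient has length at least $|y-y_0|/C$ everywhere.
Therefore $|y-y_0|\le Cs^\beta$, which proves \eqref{growth}. For the exchanged
statement, use $Y$ in place of $Z$.

By the first assertion of \S\ref{s:four}, the estimate \eqref{growth} holds for
some $\beta>0$ depending on the data. In particular, $\Gamma(x)$ is a single
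point $T(x)$ for every $x\in\Om$, and in case (ii) for every $x\in X$.

\subsection{Strict $c$-concavity}\label{s:strict}
\emph{For every $\delta>0$ there is $h>0$, depending on $\delta$ and the data,
such that for $x_0\in X_0$ and $y_0=T(x_0)$,}
\begin{equation}\label{loc}
 S^*(x_0,h)\subset B_\delta(y_0),\qquad S(y_0,h)\subset B_\delta(x_0).
\end{equation}

The first inclusion follows from \eqref{growth}. In case (ii) the hypotheses
are symmetric in $x$ and $y$ by \S\ref{s:three}, so the second follows as well.
In case (i) we first show that $\Sigma=\Gamma^{-1}(y_0)$ equals $\{x_0\}$.

Suppose not. By \S\ref{s:three}, $\Sigma\cap\Om$ contains more than one point.
Since $Y$ is a convex body in a $C^1$ chart, there is a nonempty open set of
vectors $\eta$ such that $y+t\eta\in Y$ whenever $y\in Y$, $t\ge0$ and
$|y-y_0|+t$ is small. Choose such an $\eta$ for which
$l(x)=c_y(x,y_0)\cdot\eta$ is not constant on $\Sigma\cap\Om$. Let $x_3$
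minimize $l$ on $\Sigma$, and choose $x_1\in\Sigma\cap\Om$ with $l(x_1)>l(x_3)$.
Let $x_2\in\Om$ be a point near $x_1$ on the open segment from $x_1$ to $x_3$ in
the $y_0$-chart. Then $x_2\in\Sigma$ and $l(x_1)>l(x_2)>l(x_3)$. By
\eqref{dual}, the one-sided derivative of $v$ at $y_0$ in the direction $\eta$
is $\min_\Sigma l$. Thus, as $t\downarrow0$,
\begin{equation}\label{danskin}
 G(x_3,y_0+t\eta)=o(t),\qquad
 G(x_2,y_0+t\eta)=t\big(l(x_2)-l(x_3)\big)+o(t).
\end{equation}

In the next two paragraphs constants may depend on these choices. We claim that
\begin{equation}\label{dom}
 G(x_3,\cdot)\le C_1G(x_2,\cdot)\quad\text{on } Y
\end{equation}
for some $C_1\ge1$. Since $G(x_2,\cdot)$ vanishes only at $y_0$, it suffices to
consider $y\ne y_0$ close to $y_0$. Let $s=G(x_2,y)>0$. The function
$G(x_1,\cdot)-G(x_2,\cdot)$ is at least $-s$ at $y$, and near $y_0$ its
derivative in the direction $\eta$ has a positive lower bound. Hence
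$G(x_1,y')>G(x_2,y')$ at a point $y'=y+Cs\eta\in Y$. On the other hand,
\eqref{three} says that $G(x_2,y')\ge\min\{G(x_1,y'),G(x_3,y')\}$. So
$G(x_3,y')\le G(x_2,y')$, and \eqref{dom} follows because $G$ is Lipschitz.

Let $h>0$ and $H=C_1A^2h$. We apply in turn \eqref{dom}, then \eqref{inX} with
$X_0=\{x_2\}$ and both points equal to $x_2$, then \eqref{inY} with both points
equal to $y_0$, and finally \eqref{height}:
\[
\begin{split}
 |S^*(x_2,H)\cap S^*(x_3,H)|&\ge|S^*(x_2,A^2h)|\ge C^{-1}|S(y_0,Ah)|\\
 &\ge C^{-1}|S^*(x_3,h)|\ge C^{-1}|S^*(x_3,H)| .
\end{split}
\]
By \eqref{shell}, $G(x_2,\cdot)\le CH$ on $S^*(x_3,H)$. As $H$ is arbitrary,
$G(x_2,\cdot)\le CG(x_3,\cdot)$. This contradicts \eqref{danskin}, so
$\Sigma=\{x_0\}$.

The second inclusion in \eqref{loc} now follows by compactness. Take a sequence
of counterexamples with $h\to0$, normalized so that the total mass is $1$ and
$u$ vanishes at a fixed point. Along a subsequence the potentials converge
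uniformly, the densities weakly-$*$ in $L^\infty$, and the optimal plans weakly.
The limit satisfies \eqref{dual}, its ratio \eqref{kappa} is at most $\kappa$,
and its plan is concentrated on its set $\Gamma$. It fails to be strictly
$c$-concave at a point of $X_0$, which we have just excluded.

\subsection{Proof of Theorem 1 for $n\ge3$}\label{s:proof}
Let $x_0\in X_0$ and $y_0=T(x_0)$. Consider a rectangle whose corners lie
within a distance $\rho_1$ of $(x_0,y_0)$. Since $G$ is Lipschitz, the sections
in \eqref{small} are contained in $S(y_0,C\rho_1)$ and $S^*(x_0,C\rho_1)$, for
any labelling of the corners. By \eqref{loc} and \S\ref{s:four}, we can fix
$\rho_1$, depending on the data, so that all such rectangles are $K$-balanced
with $K=C_0\sqrt\kappa$. This holds for $n=2$ as well.

By \eqref{loc} again, both forms of \S\ref{s:growth} apply with this $K$. With
$\alpha=1/(4K)$ we obtain, for all $x\in X$ and $y\in Y$,
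\begin{equation}\label{both}
 |y-y_0|^{1+1/\alpha}\le C\,G(x_0,y),\qquad
 |x-x_0|^{1+1/\alpha}\le C\,G(x,y_0).
\end{equation}
If $(x,y)\in\Gamma$, then
\[
 G(x_0,y)+G(x,y_0)=c(x_0,y)+c(x,y_0)-c(x_0,y_0)-c(x,y)\le C|x-x_0||y-y_0| .
\]
Together with \eqref{both}, this gives \eqref{main}. The regularity of the
potentials follows from $Du=c_x(\cdot,T)$ and $Dv=c_y(T^{-1},\cdot)$. In case
(i), $T(\Om)$ is open by invariance of domain. It therefore lies in the interior
of $Y$, which is $\Om^*$, and it carries all the mass of $g$. In case (ii),
$T(X)=Y$ because no set $\Gamma^{-1}(y)$ is empty.

\subsection{Proof of Theorem 1 for $n=2$}\label{s:two}
It remains to prove \eqref{both} with $\alpha=\eps_2\kappa^{-1/4}$. Let
$x_0,y_0$ and $K=C_0\sqrt\kappa$ be as in \S\ref{s:proof}. After a linear change
of the variable $y$, of bounded distortion, we have $c_{xy}(x_0,y_0)=I$. This
changes $\lambda$ and $\lambda^*$ but not their product. By the equality of
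masses, both are bounded above and below in terms of the data. Put
\[
 a(h)=\max_{S(y_0,h)}|x-x_0|,\qquad b(h)=\max_{S^*(x_0,h)}|y-y_0| .
\]
\emph{For every integer $N\ge\max\{2,\sqrt K\}$ and all $h\le h_0$,}
\begin{equation}\label{ab}
 a(h)\le\frac{C_0}{N\sqrt\lambda}\,b(8^Nh)+C\sqrt h,\qquad
 b(h)\le\frac{C_0}{N\sqrt{\lambda^*}}\,a(8^Nh)+C\sqrt h,
\end{equation}
\emph{where $C_0$ is absolute, and $C$ and $h_0$ depend on $N$ and the data.}

We prove the first inequality; the proof of the second is the same with $Y$ in
place of $Z$. Let $\sigma_0$ be $r$ divided by an upper bound for the diameters
of $X$ and $Y$ in all charts, and let $\eps$ be a small absolute constant.
Choose $\delta\le\min\{\rho,\rho_1/2\}$ such that $|c_{xy}-I|\le\eps\sigma_0$ on
$B_\delta(x_0)\times B_\delta(y_0)$, and such that $M^N\le2$ on convex subsets of
these balls. We may assume $a:=a(h)\ge\sqrt h$. The parameter $t$ below will be
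at most $C\sqrt h$, so by \eqref{loc} all the points considered lie in these
balls when $h_0$ is small.

Take $x_1\in S(y_0,h)$ with $|x_1-x_0|=a$. Let $m$ be the midpoint of $x_0$ and
$x_1$ in the $y_0$-chart, and let $w=x_1-m$ in the original coordinates, so that
$a/3\le|w|\le a$. In the $y_0$-chart, $Z(x_0,y_0)$ contains a ball of radius
$r$. It therefore contains a segment $x(t)=m+te$, $0\le t\le r$, with $|e|=1$ and
$\sigma:=|\sin\angle(e,w)|\ge\sigma_0$. For $y\in B_\delta(y_0)$,
\begin{equation}\label{rows}
\begin{split}
 c_y(x_1,y)-c_y(m,y)&=w+O(\eps\sigma a),\\
 c_y(x(t),y)-c_y(m,y)&=te+O(\eps\sigma t).
\end{split}
\end{equation}

Let $t>0$, $y\in\Gamma(x(t))$ and $H=h+G(m,y)$. We first show that
\begin{equation}\label{H}
 H\ge\gamma t,\qquad\text{where }\gamma=\sqrt\lambda\,\sigma a/C_0 .
\end{equation}
Apply the exchanged form of \eqref{harnack} to $P=S(y_0,h)$, with $2$ in place
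of $N$. It gives $G(x_1,y)\le8H$. So the triangle $\Delta$ with vertices
$m,x_1,x(t)$ in the $y$-chart lies in $S(y,8H)\cap Z(x_0,y)$. Let $\Delta'$
consist of its points whose barycentric coordinates are all at least $\frac16$.
By \eqref{rows}, $|\Delta'|\ge\sigma at/C_0$. By \eqref{harnack} with $P=\Delta$
and $6$ in place of $N$, we have $G(\cdot,y')\le C_0H$ at the three vertices for
every $y'\in\Gamma(\Delta')$. Hence the map
\[
 \Phi(y')=\big(c(x_1,y')-c(m,y'),\ c(x(t),y')-c(m,y')\big)
\]
sends $\Gamma(\Delta')$ into a square of side $C_0H$. If $L$ is the matrix with
rows $w$ and $te$, then $L^{-1}D\Phi=I+O(\eps)$ by \eqref{rows}. So $\Phi$ is
injective on $B_\delta(y_0)$ and $|\det D\Phi|\ge\sigma at/C_0$. By \eqref{mass},
\[
 \lambda\sigma at/C_0\le|\Gamma(\Delta')|\le C_0H^2/(\sigma at),
\]
which is \eqref{H}.

Next let $F(t)=G(x(t),y_0)$ and $\phi=G(\cdot,y_0)-G(\cdot,y)$. For
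$t\ge t_0:=4h/\gamma$, \eqref{H} gives
$\phi(x(t))-\phi(m)\ge F(t)+H-2h\ge F(t)+\gamma t/2$. Also
$\phi(x(2t))-\phi(x(t))\le F(2t)-F(t)$. By $M$-convexity,
\[
 \frac{F(2t)}{2t}\ge\frac1M\Big(\frac{F(t)}t+\frac\gamma4\Big).
\]
After $N$ steps we obtain $F(2^Nt_0)\ge N\gamma2^Nt_0/8=N2^{N-1}h=:h'$. Note that
$2^Nt_0\le Ch/a\le C\sqrt h$. Since $F(0)\le h\le h'/2$, we can fix
$t\in(0,2^Nt_0]$ with $F(t)=h'$, and then $h'/t\ge N\gamma/8$.

For this $t$ let $y\in\Gamma(x(t))$ and $d=y_0-y$. The four point inequality
gives first $G(x_0,y)\le Kh'\le8^Nh$, and then $G(x_1,y),\,G(m,y)\le K^2h'$.
Therefore
\[
 |d|\le b(8^Nh),\qquad \phi(x(t))-\phi(m)\ge h'/2,\qquad
 |\phi(x_1)-\phi(m)|\le Ch .
\]
The last two differences are obtained by integrating \eqref{rows} from $y$ to
$y_0$. Hence
\[
 \frac{N\gamma}{16}\le e\cdot d+C_0\eps\sigma|d|,\qquad
 \frac{|w\cdot d|}{|w|}\le\frac{Ch}a+C_0\eps\sigma|d| .
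\]
Since $|e\cdot d|\le\sigma|d|+|w\cdot d|/|w|$, we find
$N\gamma/16\le2\sigma|d|+C\sqrt h$. Dividing by $N\sqrt\lambda\,\sigma$ proves
\eqref{ab}.

Finally put $\omega=\lambda^{1/4}a+(\lambda^*)^{1/4}b$. By \eqref{ab},
\[
 \omega(h)\le C_0\kappa^{1/4}N^{-1}\omega(8^Nh)+C\sqrt h .
\]
Take the least admissible $N$ for which $C_0\kappa^{1/4}N^{-1}\le\frac12$. It is
at most an absolute multiple of $\kappa^{1/4}$. Iteration gives
$\omega(h)\le Ch^{1/(3N)}$, so \eqref{both} holds with $\alpha=1/(3N)$. This
completes the proof of Theorem~\ref{T1}.

\section{Proof of Theorem 2}

\subsection{Necessity of the hypotheses}
We follow the argument of \cite{Lo}; see also \cite[Chapter 12]{Vi}. Fix
$x_0\in\Om$ and distinct $y_0,y_1\in Y$. The function
\[
 u=\min_{i=0,1}\{c(\cdot,y_i)-c(x_0,y_i)\}
\]
is a potential for the transport of $f=1$ onto a measure carried by
$\{y_0,y_1\}$. Approximate this measure weakly by smooth positive densities of
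the same mass, and let $(u_j,v_j)$ be the potentials, with $u_j(x_0)=0$. A
subsequence converges uniformly to a pair of potentials $(\tilde u,\tilde v)$ of
the limit problem. The optimal plan determined by $u$ is concentrated on
$\{\tilde u+\tilde v=c\}$, so $D\tilde u=Du$ almost everywhere. As $\Om$ is
connected, $\tilde u=u$.

Let $q$ lie on the segment from $c_x(x_0,y_0)$ to $c_x(x_0,y_1)$. Then
$u(x)\le q\cdot(x-x_0)+C|x-x_0|^2$. So the functions
$u_j-q\cdot(x-x_0)-2C|x-x_0|^2$ have local maxima at points $x_j\to x_0$. Since
$u_j$ is $C^1$, we get $Du_j(x_j)\to q$. If $z_j\in Y$ attains the minimum in
\eqref{dual} for $u_j(x_j)$, then $c_x(x_j,z_j)=Du_j(x_j)$. A limit point
$z\in Y$ of the $z_j$ therefore satisfies
\[
 c_x(x_0,z)=q,\qquad u\le c(\cdot,z)-c(x_0,z)\ \text{ in }\Om .
\]
The first relation shows that $c_x(x_0,Y)$ is convex. By invariance of domain,
its interior is $c_x(x_0,\Om^*)$. The second relation is (L).

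\subsection{Sharpness of the exponent}
Like the examples of \cite{W}, ours are homogeneous near the origin under an
anisotropic scaling. We construct them through the partial Legendre transform.

Let $d=1$ if $n=2$, and $d=2$ if $n\ge3$. Put $\gamma=1-\frac2k$ and
$\gamma'=\gamma/d$, and define $m$ by $\gamma'=1-\frac2m$. Thus $m=k$ if $d=1$,
and $3\le m<4$ if $d=2$. Fix a smooth nondecreasing function $\chi$ with
$\chi(R)=R$ for $R\le\frac12$ and $\chi(R)=1$ for $R\ge1$. On the cylinder
$Q=\{(s,z)\in\R\times\R^d:|s|\le1,\ |z|\le1\}$ let
\[
 R=|s|^k+|z|^m,\qquad
 w=A\big(|s|^k-|z|^m\big)+s^2\chi(R)^\gamma-|z|^2\chi(R)^{\gamma'} .
\]
The $j$-th derivative of $\chi^\gamma$ is $O(R^{\gamma-j})$ for $j=1,2$, and
likewise for $\gamma'$. Since $s^2\le R^{1-\gamma}$ and $|z|^2\le R^{1-\gamma'}$,
\[
\begin{split}
 w_{ss}&=Ak(k-1)|s|^{k-2}+2\chi^\gamma+O(k^2|s|^{k-2}),\\
 -D_z^2w&=A\,D^2|z|^m+2\chi^{\gamma'}I+O(m^2|z|^{m-2}),
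\end{split}
\]
with absolute implied constants. For both values of $d$ we have
$D^2|z|^m\ge\frac14m^2|z|^{m-2}I$. So for a large absolute constant $A$,
\begin{equation}\label{w}
 C_0^{-1}R^\gamma\le w_{ss}\le C_0k^2R^\gamma,\qquad
 C_0^{-1}R^{\gamma'}I\le-D_z^2w\le C_0m^2R^{\gamma'}I .
\end{equation}
Moreover $w_s=\pm(Ak+2)$ when $s=\pm1$, and $-D_zw=(Am+2)z$ when $|z|=1$. Hence
$\Phi=(w_s,z)$ and $\Psi=(s,-D_zw)$ are homeomorphisms of $Q$ onto convex
cylinders $\ol\Om$ and $\ol{\Om^*}$. They are $C^1$ diffeomorphisms away from the
origin.

The function $U(x_1,z)=\max_{|s|\le1}\{sx_1-w(s,z)\}$ is convex on $\Om$, and
$DU=\Psi\circ\Phi^{-1}$. By \eqref{w} and $d\gamma'=\gamma$, away from the origin
\[
 C_0^{-1}k^{-2}\le\det D^2U=\frac{\det(-D_z^2w)}{w_{ss}}\le C_0m^{2d}.
\]
So $u=-U$ is the potential for $f=\det D^2U$ and $g=1$, with
$\kappa\le C_0k^2m^{2d}$. This is the bound in Theorem~\ref{T2}(ii). For $z=0$
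and small $s$ we have $w=(A+1)|s|^k$. Hence $U_{x_1}(x_1,0)$ is a positive
multiple of $x_1^{1/(k-1)}$ for small $x_1>0$. For $n>3$ we take the product with
the identity map of a cube. This completes the proof of Theorem~\ref{T2}.

\subsection{Remarks}\label{s:rem}
First, if $\Om$ is not $c$-convex, then (L) cannot be replaced by (A3w), or even
by (A3), on $\ol\Om\times\ol{\Om^*}$. In polar coordinates in the plane, let
$\Om=\{1<|x|<2,\ |\theta|<\pi-\delta\}$, and let $\Om^*$ be the unit disc. The
function $\varphi=|x|^2+\theta$ satisfies $D^2\varphi\ge I$ on $\ol\Om$. Let
\[
 c(x,y)=-x\cdot y-\eps\varphi(x)|y|^2,
\]
with the last term cut off smoothly outside a neighbourhood of
$\ol\Om\times\ol{\Om^*}$. For small $\eps$, conditions (A1) and (A2) hold on
$\R^2\times\R^2$ and $\Om^*$ is $c$-convex. Condition (A3) holds on
$\ol\Om\times\ol{\Om^*}$, because $c_{xx}=-\eps|y|^2D^2\varphi$ and
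$D_q^2|y|^2=2I+O(\eps)$. If $\delta$ is small, there are points $x_0,x_1\in\Om$
on opposite sides of the gap with
\[
 a:=\varphi(x_0)+D\varphi(x_0)\cdot(x_1-x_0)-\varphi(x_1)>0 .
\]
With $q=c_x(x_0,y)$ we have $c(x_0,y)-c(x_1,y)=(x_0-x_1)\cdot q-\eps a|y|^2$. On
the line $q\perp x_0-x_1$ this has a strict maximum at $q=0$. So (L) fails, and
by Theorem~\ref{T2}(i) there are smooth positive densities for which
$u\notin C^1(\Om)$. Thus in \cite[Theorem 1]{TW1}, where the arXiv version states
(A3) on $\Om\times\Om^*$, the condition should be understood to hold also along
the $c$-segments joining points of $\Om$.

Second, in Theorem~\ref{T1}(i) the dual potential $v$ is strictly $c$-concave on
$T(\Om)$. In contrast to the (A3) case of \cite{TW1}, it need not be so on all
of $\Om^*$. Pogorelov's function $V=|y'|^{4/3}(1+y_3^2)$ is convex on a small
ball $\Om^*\subset\R^3$ about the origin, and $\det D^2V$ lies between positive
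constants there. Take $c=-x\cdot y$, $\Om=DV(\Om^*\setminus\{y'=0\})$, $f=1$ and
$g=\det D^2V$. Then $v=-V$ is constant on a segment.

Finally, the global estimate extends to degenerate densities. Call a finite
measure $\nu\ne0$ on $Y$ \emph{doubling} with constant $\Lambda$ if, in every
$x$-chart,
\[
 \nu(P)\le\Lambda\,\nu\big(\tfrac12y+\tfrac12P\big)
 \qquad\text{for all compact convex } P\subset Y\text{ and } y\in P .
\]
Doubling measures on $X$ are defined in the same way. A density comparable to
$\operatorname{dist}(\cdot,\partial\Om^*)^a$ with $a\ge0$ is doubling, since in
each chart the distance is comparable to a concave function. For the quadratic
cost the following result is in \cite{JS}.

\begin{corollary}
Let $c,\Om,\Om^*$ be as in Theorem~\ref{T1}{\rm(ii)}, and replace $f$ and $g$ by
doubling measures of equal mass, with constant $\Lambda$. Then the conclusions
of Theorem~\ref{T1}{\rm(ii)} hold with an exponent $\alpha>0$ depending only on
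$n$ and $\Lambda$.
\end{corollary}

For the proof, use the two measures in place of Lebesgue measure in
\S\ref{s:vol} and \S\ref{s:four}. The positivity of the measure of sections, and
the analogues of \eqref{inY}, \eqref{inX} and \eqref{height}, follow directly
from doubling. For \eqref{shell} we need that the complement of
$y+(1-\frac1N)(P-y)$ in $P$ has measure at most $o(1)\nu(P)$ as $N\to\infty$, at
a rate depending only on $n$ and $\Lambda$.

By John's lemma we may assume $B_1\subset P\subset\ol B_n$. Let $d$ be the
distance to $\partial P$ in $P$. The complement in question lies in
$\{d\le2n/(N-1)\}$. For $0<s<1$, let $\{z_i\}$ be a maximal $s$-separated subset
of $\{d\le s\}$, and let $z_i'=(1-s)z_i$. The balls $B_{s/2}(z_i')$ have bounded
overlap and lie in $\{s/2<d\le(n+2)s\}$. Halving $P\cap\ol B_{(n+1)s}(z_i')$
repeatedly about $z_i'$ gives $\nu(P\cap\ol B_s(z_i))\le C\nu(B_{s/2}(z_i'))$,
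with $C=C(n,\Lambda)$. Therefore
\[
 \nu\{d\le s\}\le C\,\nu\{s/2<d\le(n+2)s\}.
\]
For $s=s_j=(2n+4)^{-j}$ the sets on the right are disjoint, so
$\nu\{d\le s_j\}\le C\nu(P)/j$, as required. The first argument of
\S\ref{s:four} now gives \eqref{four}, with $K=K(n,\Lambda)$ under
\eqref{small}. In case (ii) the arguments of \S\ref{s:growth}--\S\ref{s:proof}
make no further use of the measures, and the corollary follows.

\end{document}
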